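\documentclass[reqno,11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}
\usepackage{hyperref}

\newtheorem{defi}{Definition}[section]
\theoremstyle{definition}
\newtheorem{theorem}[defi]{Theorem}
\newtheorem*{theorem*}{Theorem}
\newtheorem{lemma}[defi]{Lemma}
\newtheorem*{coro}{Corollary}
\numberwithin{equation}{section}

\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\phi}{\varphi}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}[1]{\mathbb{P}\left[#1\right]}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\one}{\mathbf{1}}
\newcommand{\X}{\mathcal{X}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Var}{Var}

\title{The chromatic number of sparse random Borsuk graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

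\begin{document}

\begin{abstract}
Choose $n$ independent uniform points on $S^d$, and join two of them when one is within angle $\alpha$ of the antipode of the other. Let $\Delta\ge2$ be the average degree. We show that with high probability the chromatic number has order $\min\{d,(\log\Delta)^2\}$ whenever $\alpha\le c/(\sqrt d\log d)$. The constants are absolute, and $d$ may be fixed or grow with $n$. For fixed $d$ we also show that each value from $1$ to $d+1$ is the typical chromatic number for some choice of $\alpha$, which answers a question of Kahle and Martinez-Figueroa.

The usual topological lower bounds can stay below an absolute constant on these graphs even when $d+1$ colors are needed. We use instead a spectral form of the Lyusternik--Shnirelman--Borsuk theorem, proved with a Dirac operator. The same method closes the logarithmic gap in the Larman--Tamvakis bound for partitions of a ball.
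\end{abstract}

\maketitle

\section{Introduction}

For $d\ge2$ and $\alpha>0$, the Borsuk graph has the unit sphere $S^d\subset\R^{d+1}$ as its vertex set, and $x$ is adjacent to $y$ when the geodesic distance from $x$ to $-y$ is less than $\alpha$. Equivalently, $|x-y|>2-\epsilon$, where $2-\epsilon=2\cos(\alpha/2)$. For small $\alpha$ this graph has no short odd cycles, and yet the Borsuk--Ulam theorem shows that it needs $d+2$ colors \cite{EH}. It is the model example for the topological lower bounds on chromatic number that began with Lov\'asz \cite{Lovasz}.

Kahle and Martinez-Figueroa \cite{KM} studied the subgraph $G_d(n,\alpha)$ induced by $n$ random points. For fixed $d$, they showed that its chromatic number reaches $d+2$ when the average degree $\Delta$ has order $\log n$. They asked whether all the smaller values occur as well, and what happens when $d\to\infty$. Acitores Montero, Irlbeck, M\"uller and Stehl\'ik \cite{AIMS} then proved, again for fixed $d$, that $d+1$ colors are needed once $\Delta$ exceeds a constant depending on $d$. They also found the sharp threshold for bipartiteness, and obtained sharp thresholds for more colors along a set of $n$ of density one. Whether the values $3,\dots,d$ occur was left open. For $\alpha$ fixed and $d\to\infty$, similar graphs were analyzed by Feige, Langberg and Schechtman \cite{FLS}. There the chromatic number is large because independent sets are small, whereas our graphs have independent sets containing a constant fraction of the vertices.

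Our aim is to find how the chromatic number depends on the degree and the dimension together. The answer is that it grows like $(\log\Delta)^2$, regardless of the dimension, until it reaches the order of $d$. This is our main result, and it is proved in Section \ref{sec_any}.

\begin{theorem}\label{thm_main}
There are absolute constants $c,C>0$ with the following property. Let $d=d(n)\ge2$ and $\alpha=\alpha(n)\le c/(\sqrt d\log d)$, and suppose that $\Delta\ge2$. Then a.a.s.
$$c\min\{d,(\log\Delta)^2\}\le\chi(G_d(n,\alpha))\le C\min\{d,(\log\Delta)^2\}.$$
\end{theorem}

The lower bound holds in a more precise form, which reaches all the way to $d+1$ colors.

\begin{theorem}\label{thm_lower}
There are absolute constants $c,C>0$ such that if $2\le k\le d$, $\alpha\le c/\sqrt d$ and $\Delta\ge e^{C\sqrt k}$, then a.a.s. $\chi(G_d(n,\alpha))>k$. Here $k$, $d$ and $\alpha$ may depend on $n$.
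\end{theorem}

The main tool is proved first, in Section \ref{sec_spectral}. One form of the Lyusternik--Shnirelman--Borsuk (LSB) theorem says that $d$ closed sets, each disjoint from its antipodal image, cannot cover $S^d$ together with those images. We show that the uncovered part has a small Dirichlet eigenvalue.

\begin{theorem}\label{thm_spectral}
Let $m\le d$ and $t>0$, and let $A_1,\dots,A_m\subset S^d$ satisfy $\dist(A_j,-A_j)\ge t$. Then there is a nonzero $\phi\in H^1(S^d)$ which vanishes almost everywhere on every $A_j$ and $-A_j$, and satisfies
$$\int|\nabla\phi|^2\le\left(\frac{\pi^2m}{t^2}+d^2\right)\int\phi^2.$$
\end{theorem}

The term $\pi^2m/t^2$ is the first eigenvalue of an $m$-dimensional cube of side $t$, and it does not involve $d$. In the same section we show that a cover of $S^d$ by $d+2$ sets has a member of diameter $2-O(1/d)$. Larman and Tamvakis \cite{LT} proved $2-O(\log d/d)$, and Kalai \cite{Kalai} asked for this gap to be closed.

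In Section \ref{sec_fixed} we fix the dimension. We first answer the question from \cite{KM} on the intermediate values.

\begin{theorem}\label{thm_values}
Fix $d\ge2$. There are $\gamma>0$ and sequences $\alpha_2(n),\dots,\alpha_d(n)$ of order $n^{-1/d}$, with $\alpha_{k+1}\ge(1+\gamma)\alpha_k$ for large $n$, such that for each fixed $\epsilon>0$, a.a.s.
$$\chi(G_d(n,(1-\epsilon)\alpha_k))\le k<\chi(G_d(n,(1+\epsilon)\alpha_k)).$$
For every $1\le k\le d+1$ there is a sequence $\alpha(n)$ such that a.a.s. $\chi(G_d(n,\alpha))=k$.
\end{theorem}

It is conjectured in \cite{AIMS} that, in addition, $n^{1/d}\alpha_k(n)$ converges. We do not prove this.

Finally we consider the bound $\chi(G)\ge\ind\mathsf B(G)+2$, where $\ind\mathsf B(G)$ is the $\mathbb Z_2$-index of the box complex. It is at least as strong as Lov\'asz's neighborhood complex bound \cite{MZ}.

\begin{theorem}\label{thm_box}
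There are absolute constants $c,C>0$ such that, for fixed $d\ge2$ and fixed $\Delta\le e^{cd}$, a.a.s. $\ind\mathsf B(G_d(n,\alpha))\le C$.
\end{theorem}

So for $e^{C\sqrt d}\le\Delta\le e^{cd}$ the graph needs $d+1$ colors, while its box complex certifies only a bounded number. In this respect sparse random Borsuk graphs are closer to Erd\H os--R\'enyi graphs \cite{Kahle} than to the denser graphs of \cite{KM}.

\begin{defi}[Random Borsuk graph]
For $X\subset S^d$, let $G(X,\alpha)$ be the graph on $X$ in which $x$ and $y$ are adjacent when $\dist(x,-y)<\alpha$. When $X$ consists of $n$ independent uniform points we write $G_d(n,\alpha)$. We call $\Delta=nv(\alpha)$ its average degree, where $v(r)$ is the normalized measure of a cap of radius $r$.
\end{defi}

Distances on $S^d$ are geodesic, and $B(x,r)$ is the open cap with center $x$ and radius $r$. All sets are Borel. Integrals over $S^d$ use the uniform probability measure, $|A|$ is the measure of $A$, and $\pm A$ stands for $A\cup(-A)$. The nonnegative Laplacian on $S^d$ is $L$, and $\norm\cdot$ is the $L^2$ norm or the corresponding operator norm. The abbreviation a.a.s.\ means with probability tending to $1$ as $n\to\infty$. A sample of $n$ points can be coupled so that a.a.s.\ it contains a Poisson process of intensity $n/2$ and is contained in one of intensity $2n$.

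\section{A Spectral LSB Theorem}\label{sec_spectral}

The function $\phi$ will come from an index argument for a Dirac operator with a potential, as in the work of Callias \cite{Callias} and Witten \cite{Witten}. Such operators, with potentials built from distance functions, have been used to prove Gromov's band and cube inequalities for scalar curvature \cite{Gromov,Zeidler,WXY}; see \cite{HKKZ} for spectral versions. Those arguments start from a map of nonzero degree. Here we only have antipodal symmetry, and we use it through a divisibility property of the index, in the spirit of \cite{AB}.

Put $N=d+1$, and write $r=|x|$ for $x\in\R^N$. Let $\gamma_1,\dots,\gamma_N,c_1,\dots,c_{N+m}$ be pairwise anticommuting Hermitian involutions acting irreducibly on a complex vector space $V$. Recall that an irreducible system of $p$ such matrices has size $2^{\lfloor p/2\rfloor}$, and is unique up to unitary equivalence and a simultaneous change of all signs. For an odd Lipschitz map $F:\R^N\to\R^{N+m}$, define an operator on $V$-valued functions by
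$$Q_F=-i\sum_a\gamma_a\partial_a+\sum_jF_jc_j.$$
It exchanges even and odd functions. Its square is $-\nabla^2+|F|^2-i\sum_{a,j}(\partial_aF_j)\gamma_ac_j$, and the matrix $\sum_a(\partial_aF_j)\gamma_ac_j$ has norm $|\nabla F_j|$. Hence
\begin{equation}\label{eq_square}
\norm{Q_F\psi}^2\ge\int_{\R^N}|\nabla\psi|^2+\sum_j\left(F_j^2-|\nabla F_j|\right)|\psi|^2 .
\end{equation}

The basic example is $F=(sx,0)$ with $s>0$, for which we write $O_s=Q_F$. Here
$$O_s^2=-\nabla^2+s^2r^2+s\sum_aJ_a,\qquad J_a=-i\gamma_ac_a.$$
The $J_a$ are commuting Hermitian involutions, and conjugation by $\gamma_a$ changes the sign of $J_a$ only. So their common $(-1)$-eigenspace $V_0$ has dimension $2^{-N}\dim V=2^{\lfloor m/2\rfloor}$. The harmonic oscillator $-\nabla^2+s^2r^2$ has eigenvalues $sN,s(N+2),\dots$. Therefore $O_s$ has compact resolvent, its kernel is $e^{-sr^2/2}V_0$, and $\norm{O_s\psi}^2\ge2s\norm\psi^2$ for $\psi$ orthogonal to the kernel.

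For a Lipschitz map $g$ from $S^d$ to a Euclidean space, put
$$W_g=\sum_j\Big(g_j^2-\sqrt{g_j^2+|\nabla g_j|^2}\Big).$$

\begin{lemma}\label{lemma_index}
If $g:S^d\to\R^d$ is odd and Lipschitz, then some $\phi\in H^1(S^d)$ with $\norm\phi=1$ satisfies $\int(|\nabla\phi|^2+W_g\phi^2)<N^2/4$.
\end{lemma}

\begin{proof}
Take $m=d$. Let $\mathcal H$ be the completion of $C_c^\infty(\R^N;V)$ in the norm $\norm{\nabla\psi}$. Since $N\ge3$, we have Hardy's inequality $\norm{\psi/r}\le2\norm{\partial_r\psi}$. Given an odd Lipschitz map $f:S^d\to\R^{N+d}$, let $Q[f]=Q_F$, where $F(x)=\min(r,1/r)f(x/r)$. By Hardy's inequality, $Q[f]:\mathcal H\to L^2$ is bounded, and it depends continuously on $f$ in the uniform norm.

Call $f$ \emph{admissible} if $L+W_f\ge0$ as a quadratic form. For $r>1$ the potential in \eqref{eq_square} equals $W_f/r^2$. So if $f$ is admissible and $\psi$ is supported in $\{r>1\}$, then $\norm{Q[f]\psi}\ge\norm{\partial_r\psi}$, and
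$$\norm{\nabla\psi}\le\norm{Q[f]\psi}+C\norm{\psi/r}\le C'\norm{Q[f]\psi}.$$
With a cutoff function we get $\norm{\nabla\psi}\le C(\norm{Q[f]\psi}+\norm\psi_{L^2(r<2)})$ for all $\psi\in\mathcal H$. Restriction to $L^2(r<2)$ is compact, so $Q[f]$ has closed range and finite-dimensional kernel. Let $I(f)\in\mathbb Z\cup\{-\infty\}$ be the index of
$$Q[f]:\mathcal H_{\rm even}\to L^2_{\rm odd}.$$
By the stability of the semi-Fredholm index \cite[Section IV.5]{Kato}, $I$ is constant along continuous paths of admissible maps.

For the map $f=(sx,0)$ we have $W_f=s^2-sN$, so it is admissible for large $s$. We claim that then
\begin{equation}\label{eq_model}
I(sx,0)=\dim V_0 .
\end{equation}
Write $Q=Q[(sx,0)]$. It agrees with $O_s$ on the unit ball $\mathbb B$. For large $s$, its potential in \eqref{eq_square} is positive for $r\ge1/2$ and at least $s$ for $1/2\le r\le1$. Fix a smooth radial $\zeta$ supported in $\mathbb B$ and equal to $1$ for $r\le1/2$. Suppose that $Q\psi=0$ and $\zeta\psi\perp\ker O_s$. Then
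$$\sqrt s\,\norm\psi_{L^2(\mathbb B)}\le\norm{Q(\zeta\psi)}+\norm{Q((1-\zeta)\psi)}\le2\norm{\nabla\zeta}_\infty\norm\psi_{L^2(\mathbb B)}.$$
For large $s$ this forces $\psi=0$ on $\mathbb B$, and then $\psi=0$ everywhere by \eqref{eq_square}. So $\ker Q$ has dimension at most $\dim V_0$ and contains no nonzero odd function. It does contain the even functions $\exp(-s\int_0^r\min(u,1/u)\,du)\,e$ for $e\in V_0$. Finally, an odd $L^2$ function orthogonal to $Q\mathcal H_{\rm even}$ solves $Q\psi=0$ weakly. As $F$ is bounded, it lies in $H^1\subset\mathcal H$, and so it is zero. This proves \eqref{eq_model}.

Now suppose that the lemma fails, so that $L+W_g\ge N^2/4$. Since $s^2-sN\ge-N^2/4$, the map $(sx,g)$ is admissible for every $s\ge0$. For large $s$, so is $(sx,\tau g)$ for every $\tau\in[0,1]$. Hence $I(0,g)=\dim V_0$.

On the other hand, $Q[(0,g)]$ involves only $2d+1$ of our matrices. Under these, $V$ is an orthogonal sum of $2^{-d}\dim V=2\dim V_0$ irreducible subspaces. The corresponding summands of $Q[(0,g)]$ are equivalent up to sign, so they have the same index. Thus $2\dim V_0$ divides $\dim V_0$, which is impossible.
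\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_spectral}]
Discard any empty sets, and put $\beta=\pi/t$. The function
$$f_j=\tfrac12\big(\dist(\cdot,-A_j)-\dist(\cdot,A_j)\big)$$
is odd and $1$-Lipschitz, and it is at least $t/2$ on $A_j$. For large $H$, let $g_j$ be $\beta\tan(\beta f_j)$ truncated to $[-H,H]$ where $|f_j|<t/2$, and let $g_j=H\operatorname{sign}f_j$ elsewhere. Then $g_j$ is odd and Lipschitz, and almost everywhere
\begin{equation}\label{eq_tan}
|\nabla g_j|\le\beta^2+g_j^2,\qquad\text{while}\quad|g_j|=H\ \text{ and }\ \nabla g_j=0\ \text{ on }\pm A_j.
\end{equation}
So the $j$th term of $W_g$ is at least $-\beta^2-1/2$, and it equals $H^2-H$ on $\pm A_j$. Put $g_j=0$ for $m<j\le d$, and $A=\bigcup_j\pm A_j$. Lemma \ref{lemma_index} gives $\phi_H$ of norm one with
$$\int|\nabla\phi_H|^2+(H^2-H)\int_A\phi_H^2\le m\beta^2+\frac m2+\frac{N^2}4\le m\beta^2+d^2 .$$
As $H\to\infty$, a subsequence converges weakly in $H^1$ and strongly in $L^2$. The limit is the required function.
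\end{proof}

The next statement is a corollary of the proof. In it $m$ is arbitrary.

\begin{coro}
If $S^d$ is covered by $m$ sets of Euclidean diameter at most $D$, then
$$D^2\ge4-\frac{4\pi^2m}{(d+1)^2}.$$
\end{coro}

\begin{proof}
We may assume that the sets $A_j$ are closed and nonempty, and that $t=\sqrt{4-D^2}$ is positive. Then $|x+y|\ge t$ for $x,y\in A_j$. Projection onto the unit ball is $1$-Lipschitz, so $A_j^*=\{ux:u\ge1,\ x\in A_j\}$ is at Euclidean distance at least $t$ from $-A_j^*$. Define $g_j$ on $\R^N$ from $A_j^*$ as above. The operator $Q_F$ with $F=(sx,g)$ is a bounded perturbation of $O_s$, which has compact resolvent. So its index from even to odd functions is $\dim V_0>0$, and its kernel contains some $\psi$ of norm one. By \eqref{eq_square} and \eqref{eq_tan},
$$\norm{\nabla\psi}^2+H^2\int_{r\ge1}|\psi|^2\le sN+\pi^2m/t^2 .$$
Letting $H\to\infty$ and $s\to0$, we get $\psi\in H^1$ of norm one, supported in the unit ball, with $\norm{\nabla\psi}^2\le\pi^2m/t^2$. But $N=-\int x\cdot\nabla|\psi|^2\le2\norm{\nabla\psi}$, so $t^2\le4\pi^2m/N^2$.
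\end{proof}

For $m=d+2$ this gives $2-D=O(1/d)$, which is the order attained by the partition coming from a regular simplex (see \cite{Kalai}). It also shows that the Borsuk graph needs at least a constant times $d^2\alpha^2$ colors. The same is true of $G(X,\alpha)$ when $X$ is $\alpha/4$-dense. So Theorem \ref{thm_main} fails if $\alpha\sqrt d\to\infty$, and its range of $\alpha$ is optimal up to the logarithm.

\section{Random Borsuk Graph with $d$ arbitrary}\label{sec_any}

Let $K_rf(x)$ be the average of $f$ over $B(x,r)$. The operator $K_r$ is self-adjoint, preserves integrals, and has norm one. Throughout this section
$$\sigma=\alpha/\sqrt d .$$
This is the typical displacement, in any one direction, from $x$ to a random point of $B(x,\alpha)$.

The exponent in Theorem \ref{thm_main} comes from the following balance. If a set is at distance $\sigma\sqrt h$ from its antipodal image, then $K_\alpha$ has norm $e^{-\Omega(h)}$ between the two. After removing $k$ such sets and their images, the best one can hope to leave is a cube, on which $K_\alpha$ has norm $e^{-\Theta(k/h)}$. Making both norms smaller than $1/\Delta$ takes $k$ of order $(\log\Delta)^2$.

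We need two preliminary lemmas. We will use that a coordinate $\omega$ of a uniform unit vector in $\R^d$ satisfies $\E e^{s\omega}\le e^{s^2/(2d)}$, and hence $\P{\omega\ge s}\le e^{-ds^2/2}$ for $s\ge0$.

\begin{lemma}\label{lemma_caps}
Let $0<r\le1/\sqrt d$.
\begin{enumerate}
\item For $r'\ge r$ we have $v(r')/v(r)\le(r'/r)^d$. If also $r'\le1/\sqrt d$, then $v(r')/v(r)\ge\frac12(r'/r)^d$.
\item If $\dist(A,A')\ge t$, then $\norm{\one_AK_r\one_{A'}}\le2\exp(-dt^2/(4r^2))$.
\item If $\mu r^2\le d^2/10$, then $K_r$ acts on the $\mu$-eigenspace of $L$ as a scalar which is at least $\exp(-2\mu r^2/d)$.
\item Let $h>0$ and $r'=r\sqrt{1+4h/d}$. If $K_r\one_A(x)\ge2e^{-h}$ and $\dist(x,y)\le r\sqrt{h/d}$, then $K_{r'}\one_A(y)\ge e^{-3h}$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), note that $v(r)$ is proportional to $\int_0^r\sin^{d-1}\theta\,d\theta$. The function $(\sin\theta/\theta)^{d-1}$ decreases on $(0,\pi]$, and it is at least $5/6$ for $\theta\le1/\sqrt d$.

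Put $\nu=(d-1)/2$. On spherical harmonics of degree $\ell$ we have $L=\mu=\ell(\ell+2\nu)$. There $K_r$ acts as the average over $B(x,r)$ of the zonal harmonic $u(\theta)$ centered at $x$ with $u(0)=1$. By the Dirichlet--Mehler formula \cite[Section 18.10]{DLMF}, up to a factor depending only on $d$,
$$u(\theta)=(\sin\theta)^{2-d}\int_0^\theta\cos((\ell+\nu)s)(\cos s-\cos\theta)^{\nu-1}\,ds.$$
Integrating against $\sin^{d-1}\theta$ and normalizing at $\ell=0$ gives
$$K_r=\frac{\E\cos\big(\xi\sqrt{L+\nu^2}\big)}{\E\cos(\xi\nu)},$$
where $\xi$ has density proportional to $(\cos s-\cos r)^\nu$ on $[-r,r]$. The logarithm of this density is even and has second derivative at most $-\nu/(1-\cos r)\le-(d-1)/r^2$. So $|\xi|$ is stochastically dominated by the absolute value of a centered Gaussian of variance $r^2/(d-1)$. It follows that $\E\cos(\xi\nu)\ge7/8$ and $\P{|\xi|\ge t}\le\exp(-dt^2/(4r^2))$. Waves travel at unit speed, so $\one_A\cos(s\sqrt{L+\nu^2})\one_{A'}=0$ for $|s|<t$. This proves (2), by the method of \cite{CGT}.

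For (3), assume $\mu>0$ and let $q=-u'/u$. The eigenvalue equation reads
$$(q\sin^{d-1}\theta)'=(\mu+q^2)\sin^{d-1}\theta.$$
As long as $q^2\le\mu$ and $\theta\le r$, this gives $0\le q\le2\mu\tan\theta/d\le3\mu\theta/d<\sqrt\mu$. By continuity these bounds hold on all of $[0,r]$, and so $u\ge\exp(-2\mu r^2/d)$ there.

For (4), let $z$ be uniform in $B(x,r)$, let $\theta=\dist(x,z)$ and $t=\dist(x,y)$, and let $-\omega$ be the cosine of the angle between $y$ and $z$ at $x$. The exponential map is $1$-Lipschitz, so $\dist(y,z)^2\le\theta^2+t^2+2\theta t\omega$. This is less than $r'^2$ unless $\omega\ge\sqrt{2h/d}$, which has probability at most $e^{-h}$. Hence $|A\cap B(y,r')|\ge e^{-h}v(r)\ge e^{-3h}v(r')$, by (1).
\end{proof}

The second lemma is a Peierls argument. It allows us to dispose of rare local accidents at the price of one extra set.

\begin{lemma}\label{lemma_peierls}
There is an absolute constant $C_0$ with the following property. Let $R\le1/100$, and let $\mathcal Z$ be a maximal $R$-separated subset of $S^d$. Suppose that each $z\in\mathcal Z$ is \emph{bad} with probability at most $q$, and that this event is determined by the restriction of a Poisson process to $\pm B(z,5R)$. Then with probability at least $1-(C_0^dq)^{\lfloor1/(15R)\rfloor}$ there is a set $A$ such that
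$$\pm A=\bigcup_{z\text{ bad}}\pm B(z,2R)\qquad\text{and}\qquad\dist(A,-A)\ge R.$$
\end{lemma}

\begin{proof}
Form a graph on the bad points and their antipodes, joining points at distance at most $5R$. If no component contains an antipodal pair, choose one component from each antipodal pair of components. The caps of radius $2R$ around the chosen vertices form a suitable $A$.

Otherwise there is a path from some $z_1$ to $-z_1$. Let $\ell=\lfloor1/(15R)\rfloor$. For $i<\ell$, let $z_{i+1}$ be the successor of the last vertex of the path within distance $10R$ of $z_i$. Then $\dist(z_i,z_{i+1})\le15R$, all the $z_i$ are within distance $1$ of $z_1$, and the sets $\pm B(z_i,5R)$ are disjoint. So any given sequence of this kind is bad with probability at most $q^\ell$. Comparing volumes, the number of sequences is at most $2(2\pi/R)^d(2\cdot31^d)^{\ell-1}\le C_0^{d\ell}$.
\end{proof}

\subsection{Lower Bound}

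We will turn a coloring of the random graph into $k$ subsets of the sphere, each spanning few edges, and then apply Theorem \ref{thm_spectral}. Until the proof of Theorem \ref{thm_lower}, assume that $k_0\le k\le d$, where $k_0$ is a large absolute constant, and that $\alpha\le1/(100\sqrt d)$. Put
$$T=\sqrt k,\qquad\delta=e^{-300T},\qquad R=\alpha\sqrt d,\qquad\Lambda=T/\sigma^2,\qquad t=\sigma\sqrt{25T/2}.$$

The part of the sphere which obstructs a coloring may have tiny measure, so we need another notion of size. Let $\Pi$ be the projection onto the eigenspaces of $L$ with eigenvalue at most $2\Lambda$, and define
$$w(A)=\norm{\Pi\one_A}^2=\norm{\Pi\one_A\Pi}.$$
Then $w$ is monotone and subadditive, and $w(-A)=w(A)$. If some nonzero $\phi$ vanishes outside $A$ and has $\norm{\nabla\phi}^2\le\Lambda\norm\phi^2$, then $w(A)\ge1/2$ by Markov's inequality. Also, Lemma \ref{lemma_caps}(3) gives
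\begin{equation}\label{eq_w}
w(A)\le\exp(8Tr^2/\alpha^2)\,\norm{K_r\one_A}^2\qquad\text{for }r\le4\alpha.
\end{equation}

A set which spans few edges can be separated from its antipodal image by removing a part of small size.

\begin{lemma}\label{lemma_separate}
Suppose that $K_\alpha\one_{-U}<\delta^2$ on $U$. Then $U=U'\cup U''$, where $\dist(U',-U')\ge t$ and $w(U'')\le e^{-T}$.
\end{lemma}

\begin{proof}
Let $h=200T$, $r=\alpha/\sqrt{1+4h/d}\ge\alpha/2$ and $t_0=r\sqrt{h/d}\ge2t$. Put $P=\{K_r\one_U\ge2e^{-h}\}$. By Lemma \ref{lemma_caps}(4), $K_\alpha\one_U\ge e^{-3h}=\delta^2$ at all points at distance less than $t_0$ from $P$. By hypothesis, no such point lies in $-U$. So the set $U'=\{x\in U:\dist(x,P)<t_0/2\}$ is at distance at least $t$ from $-U$.

Let $U''=U\setminus U'$. Lemma \ref{lemma_caps}(2) gives $\norm{\one_PK_r\one_{U''}}^2\le4e^{-h/8}$. The inequality $(K_r(\one_{U''}f))^2\le K_r\one_U\cdot K_r(f^2)$ gives $\norm{\one_{P^c}K_r\one_{U''}}^2\le2e^{-h}$. By \eqref{eq_w}, $w(U'')\le6e^{8T-25T}\le e^{-T}$.
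\end{proof}

Next we construct a small family of test sets which detects every set of large size. Property (1) below says that almost all neighbors of a test set lie in a set that is not much bigger.

\begin{lemma}\label{lemma_test}
Let $z\in S^d$ and $M_j=2jv(4\alpha)$. There are families $\mathcal E_j$, for $j\ge1$, of at most $d^{2dj}$ subsets of $B(z,3R-\alpha)$, with the following properties.
\begin{enumerate}
\item If $E\in\mathcal E_j$, then $|E|\le4M_j/\delta$, and for each $u\ge2$ there is $E_u\subset B(z,3R)$ with
$$|E_u|\le\delta^{-3u}M_j\qquad\text{and}\qquad\int_{E_u^c}K_\alpha\one_E\le\delta^uM_j.$$
\item If $Z\subset B(z,2R)$ and $w(Z)\ge1/5$, then $|Z\cap E|\ge\delta^4M_j$ for some $j$ and some $E\in\mathcal E_j$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $K=K_{4\alpha}$. Let $\mathcal N$ be a maximal $\alpha/d$-separated subset of $B(z,2R+8\alpha)$. It has at most $(6d^{3/2})^d\le d^{2d}$ points. Let $\mathcal E_j$ consist of the sets
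$$E=\{K\one_Y\ge\delta/4\},$$
where $Y$ is a union of $j$ caps of radius $4\alpha+\alpha/d$ centered in $\mathcal N$. Then $|Y|\le M_j$, so $|E|\le4M_j/\delta$. Also $E\subset B(z,2R+17\alpha)\subset B(z,3R-\alpha)$.

For $e^{-h}\le\delta^2$, put $N_h=\{y:\dist(y,E)<4\sigma\sqrt h\}$. Lemma \ref{lemma_caps}(4) and Markov's inequality give $|N_h|\le e^{3h}M_j$. Applying Lemma \ref{lemma_caps}(2) to each shell $N_{h+i+1}\setminus N_{h+i}$, and using $|E|\le e^hM_j$, we get
$$\int_{N_h^c}K_\alpha\one_E\le\sum_{i\ge0}2e^{-4(h+i)}\sqrt{|E|\,|N_{h+i+1}|}\le11e^{-2h}M_j\le e^{-h}M_j .$$
So (1) holds with $e^{-h}=\delta^u$ and $E_u=N_h\cap B(z,3R)$.

For (2), we first find $S\subset Z$ with $\norm{K\one_S}^2>2\delta|S|$. Suppose there is none. Let $p(x,y)$ be the kernel of $K^2$, and let $f\ge0$ vanish outside $Z$. Integrating over the level sets of $f^2$ gives
$$\iint p(x,y)\min(f(x),f(y))^2\le2\delta\norm f^2 .$$
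The same integral with the maximum is at most $2\norm f^2$. By the Cauchy--Schwarz inequality, $\norm{Kf}^2\le2\sqrt\delta\norm f^2$. Then \eqref{eq_w} gives $w(Z)\le2e^{128T-150T}<1/5$, a contradiction.

The set $P=\{K\one_S\ge\delta\}$ therefore satisfies $|P|\le|S|/\delta$ and $\int_SK\one_P=\int_PK\one_S\ge\delta|S|$. We build $Y$ greedily, starting from the empty set. Whenever $K\one_{P\setminus Y}(x)\ge\delta/2$ for some $x$, add to $Y$ a cap of radius $4\alpha+\alpha/d$, centered in $\mathcal N$, which contains $B(x,4\alpha)$. Each step covers a new part of $P$ of measure at least $\delta v(4\alpha)/2$. So the process stops after $j$ steps, with $M_j\le4|S|/\delta^2$. At that point $\int_SK\one_Y\ge\delta|S|/2$. Hence $j\ge1$ and $|S\cap E|\ge\delta|S|/4\ge\delta^4M_j$.
\end{proof}

Now let $\X$ be a Poisson process of intensity $\lambda$, and put $D=\lambda v(\alpha)$. Given a proper coloring of $G(\X,\alpha)$ with classes $I_1,\dots,I_k$, define
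$$a_i(x)=\frac{\#\{y\in I_i:\dist(x,-y)<\alpha\}}D,\qquad F_i=\{a_i<\delta^{29}\},\qquad b_i=K_\alpha\one_{-F_i},$$
$$U_i=F_i\cap\{b_i<\delta^2\},\qquad Z=S^d\setminus(U_1\cup\dots\cup U_k).$$
The sets $U_i$ are a continuous version of graph containers \cite{KW,Sap}. Each of them satisfies the hypothesis of Lemma \ref{lemma_separate}. To show that $Z$ is small we use the following concentration inequality.

\begin{theorem*}[Wu {\cite[Proposition 3.1]{Wu}}]
Let $\Gamma$ be an integrable function of a Poisson process whose expected number of points is at most $\mu$. If adding a point changes $\Gamma$ by at most $1$, then $\P{\Gamma>\E\Gamma+s}\le\exp(-\frac s2\log(1+s/\mu))$ for $s>0$.
\end{theorem*}

\begin{lemma}\label{lemma_sample}
Suppose that $D\ge\delta^{-300}$. For each $z\in S^d$ there is an event $\mathcal G_z$, determined by $\X\cap\pm B(z,3R)$ and of probability at least $1-\exp(-2^d\sqrt D)$, on which every proper $k$-coloring satisfies $w(Z\cap B(z,2R))<1/5$.
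\end{lemma}

\begin{proof}
Fix $E\in\mathcal E_j$ and write $M=M_j$. The process $\mathcal Y=(-\X)\cap B(z,3R)$ is independent of $\X\cap E$. A Poisson sum with terms in $[0,1]$ and mean at most $\mu$ exceeds $3\mu$ with probability at most $e^{-\mu}$. So, except with probability $2\exp(-\delta^{35}\lambda M)$,
\begin{equation}\label{eq_counts}
\sum_{y\in\mathcal Y\setminus E_{35}}K_\alpha\one_E(y)\le3\delta^{35}\lambda M\qquad\text{and}\qquad\#(\mathcal Y\cap E_{35})\le3\delta^{-105}\lambda M .
\end{equation}
Condition on such a $\mathcal Y$. Let $\mathcal A$ be the class of functions $D^{-1}\sum_{y\in J}\one_{B(y,\alpha)}$ with $J\subset\mathcal Y\cap E_{35}$. Let $\mathcal B$ be the class of functions $K_\alpha\one_F$ with $F\subset E_7$. Let $\mathcal F$ consist of all functions
\begin{equation}\label{eq_class}
f=\min\Big\{1,\ \min_{i\le k}\big(\delta^{-29}a_i'+\delta^{-2}b_i'\big)\Big\},\qquad a_i'\in\mathcal A,\quad b_i'\in\mathcal B,
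\end{equation}
and put
$$\Gamma=\sup_{f\in\mathcal F}\Big(\lambda\int_Ef-\sum_{x\in\X\cap E}f(x)\Big).$$

Comparing $\X\cap E$ with an independent copy gives $\E\Gamma\le\mathcal R(\mathcal F)$. Here $\mathcal R(\mathcal F)=\E\sup_{f\in\mathcal F}\sum_x\epsilon_xf(x)$, the sum runs over a Poisson process of intensity $2\lambda$ on $E$, and the $\epsilon_x$ are independent uniform signs. For each $y$ we have $\E|\sum_x\epsilon_x\one_{B(y,\alpha)}(x)|\le\sqrt{2D}$. Summing over $y\in\mathcal Y\cap E_{35}$, or integrating over $y\in E_7$, we find
$$\mathcal R(\mathcal A)\le3\delta^{-105}\lambda M\sqrt{2/D},\qquad\mathcal R(\mathcal B)\le\delta^{-21}\lambda M\sqrt{2/D}.$$
The quantity $\mathcal R$ is subadditive under sums of classes. It is also subadditive under minima, by the identity $2\min(a,b)=a+b-|a-b|$ and the contraction principle \cite[Section 4.2]{LeT}. Hence
$$\E\Gamma\le k\big(\delta^{-29}\mathcal R(\mathcal A)+\delta^{-2}\mathcal R(\mathcal B)\big)\le\delta^{15}\lambda M.$$
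By Wu's inequality with $\mu=4\lambda M/\delta$, except with probability $\exp(-\delta^{35}\lambda M)$ we have
\begin{equation}\label{eq_gamma}
\Gamma\le\delta^5\lambda M.
\end{equation}

Let $\mathcal G_z$ be the event that \eqref{eq_counts} and \eqref{eq_gamma} hold for all $j$ and all $E\in\mathcal E_j$. Since $\lambda M_j\ge j4^dD$, it fails with probability at most
$$\sum_{j\ge1}3d^{2dj}\exp(-j4^d\sqrt D)\le\exp(-2^d\sqrt D).$$

Assume that $\mathcal G_z$ holds, and consider any proper $k$-coloring and any $E\in\mathcal E_j$. Let $f$ be given by \eqref{eq_class}, where $a_i'$ corresponds to $J=(-I_i)\cap E_{35}$ and $b_i'$ to $F=(-F_i)\cap E_7$. If $x\in I_i$, then $a_i'(x)=0$ because the coloring is proper. Moreover,
$$\sum_{x\in I_i}b_i'(x)=\lambda\int_{(-F_i)\cap E_7}a_i(-y)\,dy\le\lambda\delta^{29}|E_7|\le\delta^8\lambda M.$$
Therefore $\sum_{x\in\X\cap E}f(x)\le k\delta^6\lambda M\le\delta^5\lambda M$, and \eqref{eq_gamma} gives $\int_Ef\le2\delta^5M$.

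At a point of $Z$ we have $\delta^{-29}a_i+\delta^{-2}b_i\ge1$ for every $i$. So on $Z\cap E$,
$$1\le f+\delta^{-29}D^{-1}\sum_{y\in\mathcal Y\setminus E_{35}}\one_{B(y,\alpha)}+\delta^{-2}K_\alpha\one_{E_7^c}.$$
Integrating the right side over $E$ gives $|Z\cap E|\le(2\delta^5+3\delta^6+\delta^5)M<\delta^4M$. This holds for every test set, so Lemma \ref{lemma_test}(2) completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_lower}]
By \cite[Theorem 1]{AIMS}, for each fixed $d\ge2$ there is $c(d)$ such that a.a.s. $\chi(G_d(n,c(d)n^{-1/d}))>d$. This covers the finitely many $d<k_0$, if $C$ is large. For $d\ge k_0$ we may replace $k$ by $\max(k,k_0)$ and enlarge $C$. So we may use the lemmas above, for a Poisson process $\X$ of intensity $\lambda=n/2$ with $D=\Delta/2\ge\delta^{-300}$.

Apply Lemma \ref{lemma_peierls}, calling $z$ bad unless both $\mathcal G_z$ and $\mathcal G_{-z}$ hold. We obtain the set $A$ except with probability
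$$\exp\big(-2^{d-1}\sqrt D\,\lfloor1/(15R)\rfloor\big).$$
This tends to zero, because $n\le2D(\pi\sqrt d/R)^d$ forces $\max(d,D,1/R)\to\infty$.

Suppose that $A$ exists and that $G(\X,\alpha)$ has a proper $k$-coloring. Split each $U_i$ as in Lemma \ref{lemma_separate}. Since $t\le R$, Theorem \ref{thm_spectral} applies to the $k$ sets $U_1',\dots,U_{k-1}',A$. Let $\Omega$ be the complement of these sets and their antipodal images. We get a nonzero $\phi$, vanishing outside $\Omega$, whose Rayleigh quotient $\norm{\nabla\phi}^2/\norm\phi^2$ is at most
$$\pi^2k/t^2+d^2\le(0.8T+1)/\sigma^2.$$

We localize $\phi$ by averaging, as in \cite{Lieb}. Let $\zeta_x=\max(R-\dist(x,\cdot),0)$. Since $v(sR)\ge s^dv(R)$ for $s\le1$, its Rayleigh quotient is at most $(d+1)(d+2)/(2R^2)\le2/\sigma^2$. The integral $\int\zeta_x(y)^2dx$ does not depend on $y$, so the cross term cancels and
$$\frac{\int\norm{\nabla(\phi\zeta_x)}^2dx}{\int\norm{\phi\zeta_x}^2dx}=\frac{\norm{\nabla\phi}^2}{\norm\phi^2}+\frac{\norm{\nabla\zeta_x}^2}{\norm{\zeta_x}^2}\le\frac{0.8T+3}{\sigma^2}\le\Lambda.$$
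Hence $w(\Omega\cap B(x,R))\ge1/2$ for some $x$. Choose $z\in\mathcal Z$ with $B(x,R)\subset B(z,2R)$. This cap meets $\Omega$, so $z$ is not bad.

We claim that $\Omega\subset\pm Z\cup\bigcup_i\pm U_i''$. Indeed, for any other point $y\in\Omega$, both $y$ and $-y$ would lie in $U_k'$, which is impossible. Lemmas \ref{lemma_separate} and \ref{lemma_sample} now give
$$\frac12\le w(\Omega\cap B(z,2R))\le\frac25+2ke^{-\sqrt k}.$$
This is false for $k\ge k_0$.
\end{proof}

\subsection{Upper Bound}

We will cover the sphere by $O((\log\Delta)^2)$ sets, each of which induces a bipartite graph. For $U\subset S^d$, let $H_U$ be the self-adjoint operator on $L^2(U)$ with kernel $v(\alpha)^{-1}\one[\dist(x,-y)<\alpha]$. Its norm is $\norm{\one_{-U}K_\alpha\one_U}$.

\begin{lemma}\label{lemma_cover}
There is an absolute constant $C_1$ with the following property. Let $h\ge1$, $m=\lceil C_1h^2\rceil\le d$ and $\alpha\le1/(3\sqrt d)$. Then $S^d$ is covered by $2m+1$ sets $U$ with $\norm{H_U}\le4e^{-h/2}$.
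\end{lemma}

\begin{proof}
Use the sets $\{x_j\ge\sigma\sqrt h\}$ and $\{x_j\le-\sigma\sqrt h\}$ for $j\le m$, and the remaining set $\Omega=-\Omega$. For the first $2m$ sets, Lemma \ref{lemma_caps}(2) gives the bound $2e^{-h}$.

Write $x'$ for the projection of $x$ onto the first $m$ coordinates. For $x\in\Omega$ we have $|x'|^2\le mh\alpha^2/d\le m/(8d)$. A uniform point of $B(x,\alpha)$ has the form $y=x\cos\theta+u\sin\theta$, where $u$ is a uniform unit vector in $x^\perp$, and
$$|y'|^2-|x'|^2=(|u'|^2-|x'|^2)\sin^2\theta+2\langle x',u\rangle\sin\theta\cos\theta.$$
So if $|y'|\le|x'|$, then one of the following holds:
$$\theta<\alpha/2,\qquad|u'|^2<m/(4d),\qquad\langle x',u\rangle\le-\alpha m/(32d).$$
The first event has probability at most $2^{1-d}$, and the third at most $\exp(-m/(2048h))$. For the second, $x^\perp$ contains an $(m-1)$-dimensional subspace of the span of the first $m$ coordinates. The usual tail bound for the projection of a random unit vector then gives probability at most $e^{-cm}$. For large $C_1$ each of the three probabilities is at most $e^{-h}$. Writing $K_\alpha(x,y)$ for the kernel, symmetry and the Cauchy--Schwarz inequality give, for $f$ vanishing outside $\Omega$,
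\[|\langle f,K_\alpha f\rangle|\le2\iint_{|y'|\le|x'|}K_\alpha(x,y)|f(x)f(y)|\le2\sqrt{3e^{-h}}\,\norm f^2.\qedhere\]
\end{proof}

\begin{lemma}\label{lemma_cycles}
Let $b=\log(\pi/\alpha)$. Suppose that $\alpha\le1$, $\alpha b\le1/(4\sqrt d)$, $\Delta\ge1$ and $\norm{H_U}\le(e\Delta)^{-12}$. Then for odd $\ell\ge3$, the expected number of $\ell$-cycles of $G_d(n,\alpha)$ inside $U$ is at most $(e\Delta)^{-\ell}$.
\end{lemma}

\begin{proof}
The expectation is at most $\Delta^\ell\Tr H_U^\ell$. Since $\Tr H_U^2\le1/v(\alpha)\le e^{db}$ and $\ell-2\ge\ell/3$,
\begin{equation}\label{eq_trace}
\Tr H_U^\ell\le e^{db}(e\Delta)^{-4\ell}.
\end{equation}
This is enough if $\ell\ge db$.

Otherwise $\ell\alpha^2\le1/(16b)$. Let $x_0,x_1,\dots$ be the random walk with kernel $K_\alpha$. Replacing every second vertex of a cycle by its antipode shows that
$$\Tr H_U^\ell\le v(\alpha)^{-1}\P{x_{\ell-1}\in B(-x_0,\alpha)}\le e^{db}\,\P{\langle x_0,x_{\ell-1}\rangle\le0}.$$
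Write $x_{i+1}=x_i\cos\theta+u\sin\theta$ as before. The increment of $\langle x_0,x_i\rangle$ is a term of absolute value at most $\alpha^2/2$, plus the martingale increment $\langle x_0,u\rangle\sin\theta$. The latter has conditional moment generating function at most $e^{s^2\alpha^2/(2d)}$. For the event above, the martingale must fall below $-1/2$. This has probability at most $\exp(-d/(8\ell\alpha^2))\le e^{-2db}$. So $\Tr H_U^\ell\le e^{-db}$, and the geometric mean with \eqref{eq_trace} gives $\Tr H_U^\ell\le(e\Delta)^{-2\ell}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_main}]
For the lower bound, apply Theorem \ref{thm_lower} with $k=\min\{d,\lfloor(\log\Delta)^2/C^2\rfloor\}$. If this is less than $2$, the bound $\chi\ge1$ suffices.

Coloring each point by the position and sign of a coordinate of largest absolute value gives $\chi\le2d+2$, since $\alpha<2/\sqrt{d+1}$. Let $h=30\log(e\Delta)$ and $m=\lceil C_1h^2\rceil$. If $m>d$ we are done. Otherwise, for small $c$, Lemma \ref{lemma_cycles} applies to each of the sets of Lemma \ref{lemma_cover}. An odd cycle yields a walk from a point to its antipode with steps shorter than $\alpha$, so its length exceeds $\pi/\alpha$. Hence the probability that one of the sets contains an odd cycle is at most $2(2d+1)(e\Delta)^{-\pi/\alpha}$. This tends to zero, because $d\le\alpha^{-2}$ and $n\le\Delta(\pi/\alpha)^d$ force $\max(\Delta,1/\alpha)\to\infty$. Thus a.a.s. $\chi\le4m+2$.
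\end{proof}

\section{Random Borsuk Graph with $d$ constant}\label{sec_fixed}

\subsection{Distinct Thresholds}

In this subsection $d\ge2$ is fixed, constants may depend on $d$, and $a=n^{-1/d}$. By Theorem \ref{thm_lower} there is a constant $\kappa$ such that a.a.s. $\chi(G_d(n,\kappa a/2))>d$. For $2\le k\le d$ and finite $X\subset S^d$, let
$$\rho_k(X)=\sup\{\alpha\le\kappa a:\chi(G(X,\alpha))\le k\}.$$
This is nonincreasing in $X$ and $1$-Lipschitz in the position of each point. It equals either $\kappa a$ or $\dist(x,-y)$ for some $x,y\in X$.

We first show that $\rho_k$ is concentrated. We discretize in the spirit of \cite{BR}, and apply the following inequality as in \cite{BKS}.

\begin{theorem*}[Talagrand {\cite[Theorem 1.5]{Tal}}]
Let $f$ be a function of independent Bernoulli variables with mean $p\le1/2$. Let $D_i$ be the difference between its values when the $i$th variable is set to $0$ and to $1$. Then, with an absolute constant $C$,
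$$\Var f\le Cp\log(1/p)\sum_i\frac{\norm{D_i}_2^2}{1+\log(\norm{D_i}_2/\norm{D_i}_1)}.$$
\end{theorem*}

\begin{lemma}\label{lemma_concentration}
There is a deterministic $\alpha_k(n)$ such that, for a set $X$ of $n$ independent uniform points, $(\rho_k(X)-\alpha_k(n))/a\to0$ in probability.
\end{lemma}

\begin{proof}
Write $\rho=\rho_k$. Let $\X=\X_\lambda$ be a Poisson process of intensity $\lambda\in[n/2,2n]$, and put $h(y)=\rho(\X)-\rho(\X\cup\{y\})\ge0$. Let $b=C'a(\log n)^{1/d}$ with $C'$ large. We claim that
\begin{equation}\label{eq_derivative}
-\frac{d}{d\lambda}\E\rho(\X_\lambda)=\E\int h\le\frac{Cb}n.
\end{equation}
The equality is Russo's formula for Poisson processes. For the inequality, cover $S^d$ by caps of radius $b$ with bounded overlap. Each contains at least $c(b/a)^d$ disjoint caps of radius $(\kappa+1)a$. These miss $-\X$ independently, each with probability bounded below. When one does, $h$ vanishes on the concentric cap of radius $a$, since a vertex added there is isolated. By Chernoff's bound, with probability at least $1-n^{-2}$ the function $h$ vanishes on a fixed positive fraction of every cap in the cover. The $L^1$ Poincar\'e inequality on these caps then gives $\int h\le Cb\int|\nabla h|$.

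Now $|\nabla h|\le1$, and $h$ is constant near $y$ unless $\dist(y,-x)=\rho(\X\cup\{y\})$ for some $x\in\X$. Almost surely at most one pair of points of $\X$ realizes $\rho(\X)$. So the Mecke formula gives $\lambda\E\int|\nabla h|\le2$, and \eqref{eq_derivative} follows.

Partition $S^d$ into $N=\lceil n(\log n)^d\rceil$ cells of equal measure and diameter at most $\eta=Ca/\log n$ (see \cite{FS}). Pick a point $y_i$ in each cell. Let $f$ be the value of $\rho$ on the set of those $y_i$ whose cells meet $\X$. Duplicating a vertex does not change the chromatic number, so $|f-\rho(\X)|\le2\eta$. The cells are occupied independently with probability $p=1-e^{-\lambda/N}$, which has order $(\log n)^{-d}$.

By \eqref{eq_derivative}, $\E f$ changes by $O(b/\log n)$ as $\lambda$ goes from $n$ to $n+n/\log n$. Fix $\lambda$ in this interval at which its derivative is $O(b/n)$. That derivative equals $-(1-p)N^{-1}\sum_i\E D_i$, where $0\le D_i\le\kappa a$. Hence
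\begin{equation}\label{eq_influence}
p\sum_i\norm{D_i}_1\le Cb .
\end{equation}

We check that the $i$th term of Talagrand's sum is at most $Ca\norm{D_i}_1/\log n$. This is clear if $\norm{D_i}_2\ge n^{1/4}\norm{D_i}_1$, so suppose the opposite. The event that the $i$th cell is empty is independent of $D_i$, and on it $D_i\le h(y_i)+4\eta$. By rotation invariance and \eqref{eq_derivative}, $\E h(y_i)\le Cb/n$. Markov's inequality gives $\P{D_i>5\eta}\le C(\log n)^2/n$. Therefore
$$\norm{D_i}_2^2\le5\eta\norm{D_i}_1+\kappa a\norm{D_i}_2\,\P{D_i>5\eta}^{1/2}\le\frac{Ca}{\log n}\norm{D_i}_1,$$
as required. With \eqref{eq_influence} we get
$$\Var f\le Cab\,\frac{\log\log n}{\log n}=o(a^2),$$
because $d\ge2$.

Finally, couple the samples so that a.a.s.\ both $X$ and $\X_\lambda$ lie between Poisson processes of intensities $n-n/\log n$ and $n+n/\log n$. By \eqref{eq_derivative}, the values of $\rho$ on these two processes differ by $o(a)$ in mean. So we may take $\alpha_k(n)=\E f$.
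\end{proof}

Next we show that one extra color pays for an increase of the angle by a constant factor.

\begin{lemma}\label{lemma_gap}
For every sufficiently small constant $\beta>0$ and every sequence $0<\alpha\le\kappa a$, a.a.s.
$$\chi(G(X,\alpha+\beta a))\le\chi(G(X,\alpha))+1,$$
where $X$ is a set of $n$ independent uniform points.
\end{lemma}

\begin{proof}
Assume that $X$ lies in a Poisson process of intensity $2n$. Call a pair $x,y$ of its points \emph{new} if $\alpha\le\dist(x,-y)<\alpha+\beta a$. Let $R=(\kappa+1)a$, and call $z$ bad if some new pair has a point in $\pm B(z,R)$. Both points of the pair then lie in $\pm B(z,2R)$. The probability that $z$ is bad is at most
$$8n^2v(R)\big(v(\alpha+\beta a)-v(\alpha)\big)\le C\beta.$$
For small $\beta$, Lemma \ref{lemma_peierls} a.a.s.\ gives a set $A$ such that $\pm A$ contains all new pairs and $\dist(A,-A)\ge R$. Both $A$ and $-A$ are independent at angle $\alpha+\beta a$, so every new pair has a point in $A$. Take an optimal coloring of $G(X,\alpha)$, and recolor $X\cap A$ with one new color.
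\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_values}]
If $\Delta\le1/2$, the expected number of paths with $\ell$ edges is at most $n2^{-\ell}$. Odd cycles are longer than $\pi/\alpha$, so the graph is then a.a.s.\ bipartite. Hence a.a.s. $ca\le\rho_k(X)\le\kappa a/2$. By Lemma \ref{lemma_concentration}, $\alpha_k$ has order $a$ and is a sharp threshold for $k$-colorability.

Apply Lemma \ref{lemma_gap} with $\alpha=\alpha_k-\beta a/2$. The graph is a.a.s.\ $k$-colorable at this angle, so it is a.a.s.\ $(k+1)$-colorable at angle $\alpha_k+\beta a/2$. For $k<d$ and large $n$ this gives $\alpha_{k+1}\ge\alpha_k+\beta a/3\ge(1+\gamma)\alpha_k$, with $\gamma=\beta/(3\kappa)$.

For $3\le k\le d$, the angle $(\alpha_{k-1}+\alpha_k)/2$ therefore gives $\chi=k$ a.a.s. The cases $k=1,2,d+1$ were settled in \cite[Section 1]{AIMS}.
\end{proof}

\subsection{Topological Bounds}

A graph homomorphism $G\to H$ induces an equivariant map of box complexes, so $\ind\mathsf B(G)\le\ind\mathsf B(H)$; see \cite{MZ}. The only other fact we need is the following.

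\begin{theorem*}[Csorba--Lange--Schurr--Wassmer \cite{CLSW}]
If a finite graph $H$ contains no complete bipartite subgraph $K_{p,q}$, then $\ind\mathsf B(H)\le p+q-3$.
\end{theorem*}

\begin{proof}[Proof of Theorem \ref{thm_box}]
Fix an integer $l\ge(32C_0)^2$. If $d<2(l+2)$, the bound $\ind\mathsf B(G)\le\chi(G)-2\le2d$ suffices. Otherwise $(2\Delta)^{l+2}\le2^d$, provided that $c$ is small.

Assume that the vertices lie in a Poisson process of intensity $2n$, and let $R=2\alpha$, which tends to zero. Call $z$ bad if the process spans a $K_{2,l}$ in which a vertex of the smaller side lies in $\pm B(z,R)$. Such a copy lies in $\pm B(z,2R)$. Two unit balls in $\R^d$ whose centers are at distance $s\le2$ share at most a fraction $(1-s^2/4)^{d/2}\le e^{-ds^2/8}$ of their volume. So, for large $n$, the probability that $z$ is bad is at most
$$(1+o(1))\,2^{d+1}(2\Delta)^{l+2}\int_0^\infty e^{-dls^2/8}\,d\,s^{d-1}\,\mathrm ds\le\big(16/\sqrt l\big)^d .$$
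Here we used that the integral equals $\Gamma(d/2+1)(8/(dl))^{d/2}\le(4/l)^{d/2}$.

By Lemma \ref{lemma_peierls}, a.a.s.\ all copies of $K_{2,l}$ lie in $\pm A$, where $A$ and $-A$ are independent sets. In particular every copy meets $A$. Identifying all vertices in $A$ gives a homomorphism from $G_d(n,\alpha)$ to a graph with no $K_{3,l+1}$. Hence the index is at most $l+1$.
\end{proof}

\section{Further Questions}

\begin{enumerate}
\item Does $n^{1/d}\alpha_k(n)$ converge for $3\le k\le d$? By Theorem \ref{thm_values}, this is all that remains of the conjecture in \cite{AIMS} that the thresholds have the form $c_kn^{-1/d}$ with $c_2<\dots<c_d$.

\item Our results place the average degree at the threshold for $k$-colorability between $ce^{c\sqrt k}$ and $e^{C\sqrt k}$, uniformly in $d\ge k$. Is it $e^{(\pi+o(1))\sqrt k}$ as $k\to\infty$? This value is only a guess. It comes from minimizing $u^2/2+\pi^2k/(2u^2)$, the cost of crossing a slab of width $u\sigma$ while staying in a $k$-dimensional cube of that width.

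\item What is the order of the chromatic number when $\alpha\sqrt d\to\infty$? For the full Borsuk graph, the Corollary in Section \ref{sec_spectral} gives a lower bound of order $d^2\alpha^2$, and concentration of measure gives $e^{cd\alpha^2}$. It would be interesting to know whether these combine into a lower bound of order $de^{cd\alpha^2}$.
\end{enumerate}

\end{document}
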